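\documentclass[leqno,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmstar}{Theorem}
\renewcommand{\thethmstar}{\Alph{thmstar}}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\TL}{\mathrm{TL}}
\newcommand{\Cat}{\mathrm{Cat}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\begin{center}
{\LARGE\bf Quantum subgroups of free quantum groups\\[4pt] and a bound on supertransitivity}
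\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that for every $M>4$ there is a bound on the supertransitivity of subfactors with index in $(4,M]$ and principal graph different from $A_\infty$. This solves Jones's supertransitivity problem on every bounded range of indices. A random walk argument shows that high supertransitivity forces finite depth, and an arithmetic argument then excludes finite depth. We give three applications. First, one moment of the main character distinguishes $O_n^+$ and $S_n^+$ from all their proper quantum subgroups, with no assumption of easiness or homogeneity. Second, inner faithfulness of a matrix model of these quantum groups is a single rank condition. Third, each of their proper quantum subgroups lies in a maximal one.
\end{abstract}

\section{Introduction}

The free orthogonal quantum group $O_n^+$ and the quantum permutation group $S_n^+$ are due to Wang \cite{Wan95,Wan98}. The quantum subgroups of $O_n^+$ include all closed subgroups of $O_n$ and the duals of all groups generated by $n$ involutions. They are therefore usually studied under an additional hypothesis: that they contain $S_n$ (homogeneity), or that their intertwiners are spanned by partitions (easiness, in the sense of Banica and Speicher \cite{BS09}). This article proves a rigidity theorem for quantum subgroups of $O_n^+$ and $S_n^+$ that needs neither.

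Our starting point is the work of Raum and Weber \cite{RW15,RW16}, which finished the classification of orthogonal easy quantum groups. They found that the homogeneous quantum subgroups of the easy quantum group $H_n^{[\infty]}$ correspond to $S_n$-invariant normal subgroups of $\ZZ_2^{*n}$. Such a normal subgroup can be non-trivial and still contain no short non-trivial word. So $H_n^{[\infty]}$ has proper quantum subgroups whose intertwiners agree with its own up to any prescribed degree. One would like to know whether quantum subgroups of $O_n^+$ and $S_n^+$ can hide in high degrees in the same way. For the classical groups, statements which exclude this are known as Larsen's alternative \cite{Kat04,GT05}.

The question is a special case of a problem about subfactors. The standard invariant of an irreducible finite index subfactor is a planar algebra $\cP$ containing the Temperley--Lieb planar algebra $\TL$. Jones \cite{Jon12} calls it \emph{$s$-supertransitive} if $\cP_s=\TL_s$, in analogy with multiply transitive groups. Below index $4$ the series $A_k$ and $D_{2k}$ have unbounded supertransitivity. The supertransitivity problem asks whether there is a bound above index $4$, once $\TL$ itself is excluded; see \cite{Jon12,JMS14}. The largest known value is $7$, attained by the extended Haagerup subfactor \cite{BMPS12}.

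We know of two kinds of earlier results. First, the classification of subfactors of small index, begun by Haagerup \cite{Haa94}, gives the bound $7$ up to index $5\frac14$ \cite{JMS14,AMP23}. Second, following Asaeda and Yasuda \cite{AY09}, Calegari, Morrison and Snyder \cite{CMS11} proved that attaching a long arm to a fixed finite graph yields a principal graph of index above $4$ only finitely often. Calegari and Guo \cite{CG18} treated several arms. These arguments concern finite graphs whose shape away from the arms is prescribed. On the quantum group side, low moments of homogeneous quantum subgroups of $S_n^+$ are studied in \cite{McC26}.

Our main result assumes only a bound on the index.

\begin{thmstar}[See Theorem \ref{thm:main}]
\label{thm:A}
For every $M>4$ there is an integer $s(M)$ such that every $s(M)$-supertransitive subfactor planar algebra with index in $(4,M]$ is Temperley--Lieb.
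\end{thmstar}

In infinite depth and at integer index, the bound is quantitative.

\begin{thmstar}[See Theorems \ref{thm:finite-depth} and \ref{thm:integer}]
\label{thm:B}
There is an absolute constant $C$ with the following property. Let $\cP\neq\TL$ be an $s$-supertransitive subfactor planar algebra of index $\lambda>4$.
\begin{enumerate}
\item If $\cP$ has infinite depth, then $s\leq C\lambda\log\lambda$.
\item If $\cP$ has finite depth and $\lambda$ is an integer, then $s\leq 7$.
\end{enumerate}
\end{thmstar}

This answers the question about quantum groups. We write $\chi$ for the character of the fundamental representation and $\Cat_k$ for the $k$-th Catalan number.

\begin{thmstar}[See Theorem \ref{thm:moments}]
\label{thm:C}
There is an absolute constant $C$ such that the following statements hold.
\begin{enumerate}
\item If $n\geq3$ and $G\subset O_n^+$ satisfies $\int_G\chi^{2k}=\Cat_k$ for some $k\geq Cn^2\log n$, then $G=O_n^+$.
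\item If $n\geq5$ and $G\subset S_n^+$ satisfies $\int_G\chi^{k}=\Cat_k$ for some $k\geq Cn\log n$, then $G=S_n^+$.
\end{enumerate}
\end{thmstar}

Consequences for matrix models and for maximal quantum subgroups are drawn in Section \ref{sec:applications}. We do not obtain a bound that is independent of the index, so the strongest form of Jones's problem is not settled here. In finite depth and at non-integer index, our proof uses compactness and gives no explicit bound.

The proof starts from an element of $\cP$ orthogonal to $\TL$ with the least possible number $2m$ of legs. We use it in two ways to study the random walk on the principal graph. It gives a mixing inequality, which compares the averages of a function over the Jones--Wenzl objects of lengths $m-1$ and $m+1$. It also gives a Harnack inequality for positive harmonic functions, whose constant is just good enough to apply the mixing inequality to the Green function. For large $m$ the walk then escapes to infinity more slowly than its spectral gap permits, and so the graph must be finite. For finite graphs we compare Frobenius--Schur indicators with the equidistribution of roots of unity.

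The mixing inequality uses an idea of Sarnak and Xue \cite{SX91}: an intertwiner supported on large irreducible representations has operator norm much smaller than its Hilbert--Schmidt norm. The use of estimates for small cyclotomic integers in the study of principal graphs comes from \cite{CMS11}.

\section{Preliminaries}

\subsection{Subfactor planar algebras}

We refer to \cite{Jon99,Pop95,JMS14} for subfactor planar algebras and their realisation by subfactors. Throughout, $\cP$ is a subfactor planar algebra of index $\lambda=\delta^2>4$, and we write $\delta=q+q^{-1}$ with $q>1$.

The projections of $\cP$ form a rigid C$^*$-2-category with two shadings and simple units. We call its 1-morphisms \emph{objects} and write their tensor product by juxtaposition. The single strand is a generating object $X$, and $X^k$ denotes an alternating product of $k$ factors $X$ and $\bar X$. Thus $\cP_k=\End(X^k)$. Shadings are suppressed, since they are determined by the requirement that all products be defined. A morphism $X^j\to X^k$ is said to have $j+k$ \emph{legs}.

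Every object $U$ has standard solutions $R_U:\one\to\bar UU$ and $\bar R_U:\one\to U\bar U$ of the conjugate equations. They define a faithful positive trace $\Tr$, the dimension $d(U)=\Tr(1_U)$, which is at least $1$ for $U\neq0$, and partial traces
\begin{equation*}
\rE_W:\End(UW)\to\End(U),\qquad \rE_W(y)=(1\ot\bar R_W^*)(y\ot1)(1\ot\bar R_W).
\end{equation*}
These preserve $\Tr$ and satisfy $\rE_W((1\ot w)y)=\rE_W(y(1\ot w))$ for $w\in\End(W)$. A \emph{rotation} of a morphism is obtained by bending legs between its source and its target. Rotations preserve the norm $\|y\|_2=\Tr(y^*y)^{1/2}$.

The non-crossing pairings are linearly independent and span the planar subalgebra $\TL$. We write $f_k$ both for the Jones--Wenzl projection in $\TL_k$ and for the corresponding subobject of $X^k$. Its dimension $d_k$ satisfies
\begin{equation}
\label{eq:dk}
d_k=q^k+q^{k-2}+\dots+q^{-k},\qquad q^k\leq d_k\leq\frac{q^k}{1-q^{-2}}.
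\end{equation}
We have $\bar f_k\cong f_k$, $f_kX\cong f_{k+1}\oplus f_{k-1}$ and $f_kf_k\cong\bigoplus_{j=0}^kf_{2j}$, by morphisms from $\TL$. If $e$ denotes the cup-cap diagram on the first two strands, so that $e^2=\delta e$, then Wenzl's recursion \cite{Wen87} reads
\begin{equation}
\label{eq:wenzl}
f_{k+1}=1\ot f_k-\frac{d_{k-1}}{d_k}\,(1\ot f_k)\,e\,(1\ot f_k).
\end{equation}

\subsection{Supertransitivity}

If $\cP_s=\TL_s$, then $\cP_k=\TL_k$ for all $k\leq s$, as one sees by taking partial traces. In this case $f_0,\dots,f_s$ are simple and pairwise non-isomorphic. For $\cP\neq\TL$ we put
\begin{equation*}
m=\min\{k \mid \cP_k\neq\TL_k\}.
\end{equation*}
Every morphism with fewer than $2m$ legs then belongs to $\TL$. We fix a non-zero element $S\in\cP_m$ orthogonal to $\TL_m$.

\begin{lemma}
\label{lem:rotations}
Let $1\leq j\leq m$ and let $v:X^{m-j}\to X^{m+j}$ be a rotation of $S$, with either shading. Then $v=f_{m+j}vf_{m-j}$ and $v^*v=d_{m-j}^{-1}\|S\|_2^2\,f_{m-j}$.
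\end{lemma}

\begin{proof}
Joining two neighbouring legs of $S$ gives a morphism with $2m-2$ legs that is orthogonal to $\TL$, and hence is zero. This proves the first formula. The second follows because $f_{m-j}$ is simple and $\|v\|_2=\|S\|_2$.
\end{proof}

The following theorem is used only to keep $q$ away from $1$.

\begin{theorem}[See \cite{Haa94,JMS14}]
\label{thm:haagerup}
If $\cP\neq\TL$ has index $\lambda>4$ and $\dim\cP_1=1$, then $\lambda\geq(5+\sqrt{13})/2$. In particular, $q^2>5/3$.
\end{theorem}

\subsection{The random walk on the principal graph}

The vertex set $V$ of the \emph{principal graph} consists of the isomorphism classes of simple summands of $\one,X,X\bar X,X\bar XX,\dots$. The number of edges between $\alpha$ and $\beta$ is $\dim\Hom(\beta,\alpha X)$. This graph is connected, bipartite and locally finite, and $\cP$ has \emph{finite depth} if it is finite. We write $|\alpha|$ for the distance from $\alpha$ to $\one$. We give $V$ the measure $\pi(\alpha)=d(\alpha)^2$ and put $\lang\phi,\psi\rangle=\sum_\alpha\pi(\alpha)\phi(\alpha)\psi(\alpha)$. All functions on $V$ are real valued.

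Let $\phi$ be such a function and let $U$ be an object whose simple summands lie in $V$. We denote by $\phi_U\in\End(U)$ the central element acting by $\phi(\alpha)$ on the $\alpha$-isotypic part. It is natural in $U$. The formula
\begin{equation*}
(P_k\phi)(\alpha)=\frac{\Tr(\phi_{\alpha f_k})}{d(\alpha)d_k}
\end{equation*}
defines a Markov operator $P_k$, which averages over vertices at distance at most $k$. Equivalently,
\begin{equation}
\label{eq:partial}
\rE_{f_k}(\phi_{Uf_k})=d_k\,(P_k\phi)_U.
\end{equation}
By Frobenius reciprocity, $P_k$ is a self-adjoint contraction of $\ell^2(V,\pi)$. We write $P=P_1$. The fusion rule for $f_kX$ gives $P_k=p_k(P)$, where
\begin{equation*}
p_k(x)=t_k(\delta x)/d_k,\qquad t_0=1,\quad t_1(y)=y,\quad t_{k+1}(y)=yt_k(y)-t_{k-1}(y).
\end{equation*}
Finally, $\sigma_k(\phi)=\bigl(P_k(\phi^2)-(P_k\phi)^2\bigr)^{1/2}$ is the standard deviation of $\phi$ under $P_k$. It is again a function on $V$.

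\begin{lemma}
\label{lem:chebyshev}
Let $1\leq z\leq q$ and $x=(z+z^{-1})/\delta$. Then $p_k(x)>0$ and $z/q\leq p_k(x)/p_{k-1}(x)\leq x$ for all $k\geq1$.
\end{lemma}

\begin{proof}
For $y=z+z^{-1}$ we have $t_k(y)=z^k+z^{k-2}+\dots+z^{-k}>0$. Put $r_k=t_k(y)/t_{k-1}(y)$. Then $r_k/z=1+(z^2+z^4+\dots+z^{2k})^{-1}$ decreases with $z$, which gives the lower bound. The identities $r_1/y=1$ and $r_{k+1}/y=1-1/(yr_k)$ show inductively that $r_k/y$ is non-decreasing in $z$. This gives the upper bound.
\end{proof}

\subsection{Fusion categories and cyclotomic integers}

If $\cP$ has finite depth, then the even vertices of its principal graph are the simple objects of a unitary fusion category $\cC$. It is generated by $Y=X\bar X$, and $d(Y)=\lambda$. Multiplication by $Y$ on the fusion ring is given by a positive semidefinite, irreducible matrix with non-negative integer entries. Its Perron--Frobenius eigenvalue is $\lambda$, with eigenvector $(d(\alpha))_\alpha$ and $d(\one)=1$. So the dimensions of all objects of $\cC$ lie in $\QQ(\lambda)$, and so does $\dim\cC=\sum_\alpha d(\alpha)^2$. We write $\theta_Z$ for the twist of a simple object $Z$ in the Drinfeld centre of $\cC$.

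\begin{theorem}
\label{thm:fusion}
Let $\cC$ be a unitary fusion category.
\begin{enumerate}
\item \textup{(See \cite[Corollary 8.54]{ENO05}.)} Dimensions of objects of $\cC$ are cyclotomic integers.
\item \textup{(See \cite[Theorem 2.13]{Ost15}.)} Let $\tau$ be the trace on the fusion algebra that returns the coefficient of $\one$. Write $\tau=\sum_Ew_E\Tr_E$, summing over the irreducible representations $E$ of that algebra. Then each $w_E$ equals $d(Z_E)/\dim\cC$ for a simple object $Z_E$ of the centre.
\item \textup{(See \cite{Eti02} and \cite[Theorem 4.1]{NS07}.)} The twists $\theta_Z$ are roots of unity. For $U\in\cC$ and $k\geq1$, the trace of the cyclic rotation on $\Hom(\one,U^{\ot k})$ is
\begin{equation*}
\frac1{\dim\cC}\sum_Z d(Z)\dim\Hom\nolimits_\cC(U,Z)\,\theta_Z^k.
\end{equation*}
With $\theta_Z^k$ replaced by $1$, this expression equals $d(U)$.
\end{enumerate}
\end{theorem}

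We also need two results from number theory.

\begin{theorem}[See \cite{Sie45}]
\label{thm:siegel}
The conjugates of a totally positive algebraic integer different from $1$ have arithmetic mean at least $3/2$.
\end{theorem}

\begin{theorem}[See \cite{Lox72}]
\label{thm:loxton}
For every $M$ there is $N$ such that each cyclotomic integer whose conjugates all have modulus at most $M$ is a sum of at most $N$ roots of unity.
\end{theorem}

\subsection{Quantum subgroups of $O_n^+$ and $S_n^+$}

We use Woronowicz's compact matrix quantum groups \cite{Wor87}. The algebra $C(O_n^+)$ is the universal C$^*$-algebra generated by self-adjoint elements $u_{ij}$ that form a unitary $n\times n$ matrix $u$. Requiring the $u_{ij}$ to be projections gives $C(S_n^+)$. For a quantum subgroup $G$, let $\Fix_G(u^{\ot k})$ be the space of invariant vectors in $(\CC^n)^{\ot k}$. Its dimension is $\int_G\chi^k$, where $\chi=\sum_iu_{ii}$. By Tannaka--Krein duality \cite{Wor88}, these spaces determine $G$.

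\begin{theorem}[See \cite{Ban96,Ban99,Ban05}]
\label{thm:banica}
\mbox{}
\begin{enumerate}
\item For $G\subset O_n^+$, the spaces $\cP_k=\End_G(u^{\ot k})\cong\Fix_G(u^{\ot 2k})$ form a subfactor planar algebra of index $n^2$. It equals $\TL$ if $G=O_n^+$.
\item For $G\subset S_n^+$ with $\dim\Fix_G(u)=1$, the spaces $\cP_k=\Fix_G(u^{\ot k})$ form a subfactor planar algebra of index $n$. It equals $\TL$ if $G=S_n^+$.
\end{enumerate}
\end{theorem}

\section{Highly supertransitive planar algebras have finite depth}

The aim of this section is the first part of Theorem \ref{thm:B}.

\begin{theorem}
\label{thm:finite-depth}
There is an absolute constant $C$ such that $m\leq C\lambda\log\lambda$ for every subfactor planar algebra $\cP\neq\TL$ of infinite depth and index $\lambda>4$.
\end{theorem}

Throughout the section we assume that $\cP\neq\TL$ and $m\geq5$, with no assumption on the depth. In particular $q^2>5/3$. We put
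\begin{equation*}
a=\Bigl\lfloor\frac{m-1}2\Bigr\rfloor,\qquad b=m+1-a,\qquad \Delta=P_{m-1}-P_{m+1}.
\end{equation*}
Constants implied by the notation $O(\cdot)$ are absolute.

\subsection{A mixing inequality}

\begin{proposition}
\label{prop:mixing}
Let $\phi,\psi$ be functions on $V$, one of which has finite support. Then
\begin{equation*}
|\langle\phi,\Delta\psi\rangle|\leq3q^{2-a}\,\langle\sigma_a(\phi),\sigma_b(\psi)\rangle.
\end{equation*}
\end{proposition}

\begin{proof}
All sums below are finite. We write $A=f_a$ and $B=f_b$, so that $f_{m+1}$ is a subobject of $AB$.

\textbf{An intertwiner representing $\Delta$:}
Lemma \ref{lem:rotations} provides an isometry $v:f_{m-1}\to f_{m+1}$ for each shading. Put
\begin{equation*}
T=vv^*-\frac{d_{m-1}}{d_{m+1}}f_{m+1}\in\End(AB).
\end{equation*}
Then $\Tr(T)=0$ and $\|T\|_2^2\leq d_{m-1}$. Since $f_{m+1}\TL_{m+1}f_{m+1}=\CC f_{m+1}$, the morphism $T$ is orthogonal to $\TL$. Naturality of $\psi$ gives
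\begin{equation}
\label{eq:represent}
\Tr\bigl((1_\alpha\ot T)\,\psi_{\alpha AB}\bigr)=d(\alpha)\,d_{m-1}\,(\Delta\psi)(\alpha).
\end{equation}

\textbf{Its rotation has small norm:}
Consider
\begin{equation*}
\widehat T=(1_{\bar AA}\ot\bar R_B^*)(1_{\bar A}\ot T\ot1_{\bar B})(R_A\ot1_{B\bar B}):B\bar B\to\bar AA.
\end{equation*}
This is a rotation of $T$, so it is orthogonal to $\TL$ and $\|\widehat T\|_2^2\leq d_{m-1}$. Since $2a<m$, the decomposition $\bar AA\cong\bigoplus_{j=0}^af_{2j}$ is into pairwise non-isomorphic simple objects. The component $B\bar B\to f_{2j}$ of $\widehat T$ is orthogonal to $\TL$ and has $2b+2j$ legs. It therefore vanishes if $b+j<m$, that is, if $j<a-1$. So $\widehat T\widehat T^*$ acts by a non-negative scalar on each of $f_{2a-2}$ and $f_{2a}$, and by zero on the other summands. Taking the trace, we obtain
\begin{equation}
\label{eq:norm}
\|\widehat T\|^2\leq\frac{d_{m-1}}{d_{2a-2}}.
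\end{equation}
As $a\geq2$, the component for $j=0$ vanishes, which says that $R_A^*\widehat T=0$. Since $\widehat T\bar R_B\in\Hom(\one,\bar AA)=\CC R_A$, we also have $\widehat T\bar R_B=0$.

\textbf{Summing over the middle vertex:}
For each $\alpha,\gamma\in V$ choose an orthonormal basis of isometries $w:\gamma\to\alpha A$. Summing over $\gamma$ and $w$ gives $\sum ww^*=1_{\alpha A}$. Write $w=(w'\ot1_A)(1_\gamma\ot R_A)$, where $w':\gamma\bar A\to\alpha$ is a rotation of $w$. By Frobenius reciprocity, the morphisms $(d(\alpha)/d(\gamma))^{1/2}w'^*$ form an orthonormal basis of isometries $\alpha\to\gamma\bar A$. For fixed $\gamma$ we therefore have
\begin{equation*}
\sum_{\alpha,w}d(\alpha)\phi(\alpha)\,w'^*w'=d(\gamma)\,\phi_{\gamma\bar A}.
\end{equation*}
Multiply \eqref{eq:represent} by $d(\alpha)\phi(\alpha)$, sum over $\alpha$ and insert $\sum ww^*$. This yields
\begin{align*}
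d_{m-1}\langle\phi,\Delta\psi\rangle
&=\sum_{\gamma,\alpha,w}d(\alpha)\phi(\alpha)\Tr\bigl((w^*\ot1_B)(1_\alpha\ot T)(w\ot1_B)\,\psi_{\gamma B}\bigr)\\
&=\sum_\gamma d(\gamma)\Tr\bigl((1_\gamma\ot R_A^*\ot1_B)(\phi_{\gamma\bar A}\ot T)(1_\gamma\ot R_A\ot1_B)\,\psi_{\gamma B}\bigr)\\
&=\sum_\gamma\pi(\gamma)\;\xi_\gamma^*(1_\gamma\ot\widehat T)\eta_\gamma.
\end{align*}
In the last line we applied $\rE_B$, identified $\End(\gamma)$ with $\CC$, and put
\begin{equation*}
\xi_\gamma=(\phi_{\gamma\bar A}\ot1_A)(1_\gamma\ot R_A),\qquad
\eta_\gamma=(\psi_{\gamma B}\ot1_{\bar B})(1_\gamma\ot\bar R_B).
\end{equation*}

\textbf{The estimate:}
Since $R_A^*\widehat T=0$ and $\widehat T\bar R_B=0$, the term indexed by $\gamma$ does not change when constants are subtracted from $\phi$ and $\psi$. We subtract $(P_a\phi)(\gamma)$ and $(P_b\psi)(\gamma)$, respectively. Then \eqref{eq:partial} gives $\|\xi_\gamma\|^2=d_a\,\sigma_a(\phi)(\gamma)^2$ and $\|\eta_\gamma\|^2=d_b\,\sigma_b(\psi)(\gamma)^2$. Together with \eqref{eq:norm}, this proves the inequality with the constant
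\begin{equation*}
\Bigl(\frac{d_ad_b}{d_{m-1}d_{2a-2}}\Bigr)^{1/2}\leq\frac{q^{2-a}}{1-q^{-2}}\leq3q^{2-a},
\end{equation*}
where we used \eqref{eq:dk}.
\end{proof}

\subsection{A spectral gap}

\begin{proposition}
\label{prop:gap}
There are absolute constants $m_0$ and $x_0\in(0,1)$ such that, for $m\geq m_0$, the spectrum of $P$ on $\ell^2(V,\pi)$ is contained in $[-x_0,x_0]\cup\{\pm1\}$. If moreover $V$ is infinite, then $\|P\|\leq x_0$.
\end{proposition}

\begin{proof}
For finitely supported $\phi$ we have $\|\sigma_k(\phi)\|^2=\langle\phi,(1-P_k^2)\phi\rangle$. Proposition \ref{prop:mixing} and the Cauchy--Schwarz inequality give
\begin{equation*}
|\langle\phi,\Delta\phi\rangle|\leq3q^{2-a}\langle\phi,(1-P_a^2)\phi\rangle^{1/2}\langle\phi,(1-P_b^2)\phi\rangle^{1/2}.
\end{equation*}
Applying this to approximate eigenvectors, we see that each point $x$ of the spectrum satisfies
\begin{equation}
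\label{eq:spectrum}
|p_{m-1}(x)-p_{m+1}(x)|\leq3q^{2-a}(1-p_a(x)^2)^{1/2}(1-p_b(x)^2)^{1/2}.
\end{equation}
Suppose that $x=(z+z^{-1})/\delta$ with $q^{2/3}\leq z<q$. By Lemma \ref{lem:chebyshev}, the left-hand side of \eqref{eq:spectrum} is at least
\begin{equation*}
(z/q)^{m-1}(1-x^2)\geq q^{-m/3}(1-x)\geq q^{-m/3}\,\frac{q-1}\delta\,(1-z/q).
\end{equation*}
By the same lemma and $a\leq b$, the right-hand side is at most
\begin{equation*}
3q^{2-a}\bigl(1-(z/q)^{2b}\bigr)\leq6b\,q^{3-m/2}(1-z/q).
\end{equation*}
Hence $q^{m/6-3}=O(m)$. As $q^2>5/3$, this is impossible for $m$ beyond an absolute constant.

The spectrum is symmetric, because the graph is bipartite. The function $(q^{2/3}+q^{-2/3})/(q+q^{-1})$ is decreasing in $q>1$, and we take for $x_0$ its value at $q^2=5/3$. This proves the first assertion.

If $1$ belongs to the spectrum, it is isolated and hence an eigenvalue. A square summable harmonic function on a connected graph is constant. Since $\pi\geq1$, this forces $V$ to be finite.
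\end{proof}

\subsection{A Harnack inequality}

On the graph $A_\infty$ of $\TL$, the Green function is harmonic away from the root, and its ratio along an edge tends to $q^2$. We now show that such ratios cannot occur if $\cP\neq\TL$ and $m$ is large.

\begin{proposition}
\label{prop:harnack}
There is an absolute constant $m_1$ such that the following holds for $m\geq m_1$. Let $\rho\geq0$ be a function on $V$ with $P\rho=\rho$ on the ball of radius $m+1$ around a vertex $\alpha$. Then $\rho(\alpha)\leq(q^2-\frac13)\rho(\beta)$ for every neighbour $\beta$ of $\alpha$.
\end{proposition}

\begin{proof}
For an object $U$ with summands in $V$ and for $k\geq1$, put
\begin{equation*}
F_k(U)=\rE_{X^{k-1}}\bigl((1_U\ot f_k)\,\rho_{UX^k}\bigr)\in\End(UX).
\end{equation*}
This is natural in $U$. Define positive numbers $c_k$, $k\geq1$, by $c_0=0$, $c_1=1$ and $c_{k+1}=d_k^2+c_{k-1}$.

\textbf{A formula for $F_k$:}
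We claim that
\begin{equation}
\label{eq:F}
d_{k-1}F_k(U)=c_k\,\rho_{UX}-c_{k-1}\,\rho_U\ot1_X,
\end{equation}
provided that $P\rho=\rho$ within distance $k-1$ of the summands of $U$. This is clear for $k=1$.

For the inductive step, insert \eqref{eq:wenzl} into $F_{k+1}(U)$. By \eqref{eq:partial} and harmonicity, the first term contributes $d_k\rho_{UX}$. In the second term, one factor $1\ot f_k$ can be moved around the partial trace and past the central element $\rho$. Hence
\begin{equation*}
F_{k+1}(U)=d_k\,\rho_{UX}-\frac{d_{k-1}}{d_k}\,\rE_X\bigl((1_U\ot e)F_k(UX)\bigr).
\end{equation*}
Naturality gives $(1_U\ot e)\rho_{UX^2}=\rho_U\ot e$, and we have $\rE_X(e)=1_X$. So the induction hypothesis for $UX$ yields
\begin{equation*}
d_kF_{k+1}(U)=d_k^2\,\rho_{UX}-c_k\,\rho_U\ot1_X+c_{k-1}\,\rho_{UX}.
\end{equation*}
This is \eqref{eq:F} for $k+1$.

\textbf{Comparing $F_{m+2}$ with $F_{m-2}$:}
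Normalise $S$ so that $\|S\|_2^2=d_{m-2}$. Lemma \ref{lem:rotations} gives an isometry $v:f_{m-2}\to f_{m+2}$. Bending its first outgoing leg to the source, we write $v=(1_X\ot\tilde v)(\bar R_X\ot1)$. By the same lemma,
\begin{equation*}
\tilde v^*\tilde v=\frac{d_{m-2}}{d_{m-1}}f_{m-1}.
\end{equation*}
Let $y\in\End(\alpha X)$ be the projection onto the $\beta$-isotypic part. We regard it as acting on longer products by adding strands on its right. Expanding $f_{m-1}$ by \eqref{eq:wenzl} and using the conjugate equations, we find
\begin{align*}
(1_\alpha\ot v^*)\,y\,(1_\alpha\ot v)
&=(1_\alpha\ot\bar R_X^*\ot1)(y\ot\tilde v^*\tilde v)(1_\alpha\ot\bar R_X\ot1)\\
&=\frac{d_{m-2}}{d_{m-1}}\frac{\Tr(y)}{d(\alpha)}\,1_\alpha\ot f_{m-2}
-\frac{d_{m-3}}{d_{m-1}}\,(1_\alpha\ot f_{m-2})\,y\,(1_\alpha\ot f_{m-2}).
\end{align*}
Now $vv^*\leq f_{m+2}$, the projection $y$ is positive, and $\rho_{\alpha X^{m+2}}$ is positive and central. Therefore
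\begin{align*}
\Tr\bigl(yF_{m+2}(\alpha)\bigr)
&\geq\Tr\bigl((1_\alpha\ot v^*)\,y\,(1_\alpha\ot v)\,\rho_{\alpha X^{m-2}}\bigr)\\
&=\frac{d_{m-2}^2}{d_{m-1}}\,\rho(\alpha)\Tr(y)-\frac{d_{m-3}}{d_{m-1}}\Tr\bigl(yF_{m-2}(\alpha)\bigr).
\end{align*}
We substitute \eqref{eq:F}, divide by $\Tr(y)$ and use $d_{m-2}^2+c_{m-3}=c_{m-1}$. The result is
\begin{equation}
\label{eq:harnack}
\Bigl(\frac{c_{m+1}}{d_{m+1}}+\frac{c_{m-1}}{d_{m-1}}\Bigr)\rho(\alpha)
\leq\Bigl(\frac{c_{m+2}}{d_{m+1}}+\frac{c_{m-2}}{d_{m-1}}\Bigr)\rho(\beta).
\end{equation}

\textbf{The constant:}
We have $d_k=(q^{k+1}-q^{-k-1})/(q-q^{-1})$ and $c_k=d_{k-1}^2+d_{k-3}^2+\dotsb$. Hence, uniformly for $q^2>5/3$,
\begin{equation*}
d_k=\frac{q^k}{1-q^{-2}}\bigl(1+O(q^{-2k})\bigr),\qquad
c_k=\frac{q^{2k}}{(q-q^{-1})^2(1-q^{-4})}\bigl(1+O(kq^{-2k})\bigr).
\end{equation*}
The right-hand coefficient in \eqref{eq:harnack}, divided by the left-hand one, is thus
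\begin{equation*}
\frac{q^3+q^{-3}}{q+q^{-1}}\bigl(1+O(mq^{4-2m})\bigr)=q^2-1+q^{-2}+O(mq^{6-2m}).
\end{equation*}
Since $q^{-2}<3/5$, this is at most $q^2-\frac13$ once $m$ exceeds an absolute constant.
\end{proof}

\subsection{Finiteness of the principal graph}

\begin{proof}[Proof of Theorem \ref{thm:finite-depth}]
We may assume that $m\geq\max(5,m_0,m_1)$. Then $\|P\|\leq x_0$ by Proposition \ref{prop:gap}. Let $1_{\{\one\}}$ be the indicator function of the root, and consider the Green function
\begin{equation*}
g=\sum_{k\geq0}P^k1_{\{\one\}}\in\ell^2(V,\pi).
\end{equation*}
It is non-negative and satisfies $(1-P)g=1_{\{\one\}}$. We apply Proposition \ref{prop:mixing} to $g$ and $\psi_r(\alpha)=\max(r-|\alpha|,0)$, and let $r\to\infty$.

\textbf{The left-hand side:}
Since $p_k(1)=1$, we have $p_{m-1}(x)-p_{m+1}(x)=(1-x)Q(x)$ for a polynomial $Q$. Lemma \ref{lem:chebyshev} gives $Q(x)\geq(1+x)p_{m-1}(x)$ for $x$ slightly below $1$, so $Q(1)\geq2$. Moreover,
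\begin{equation*}
\langle g,\Delta\psi_r\rangle=\langle(1-P)g,Q(P)\psi_r\rangle=(Q(P)\psi_r)(\one).
\end{equation*}
For large $r$, the last expression differs from $Q(1)r$ by a constant independent of $r$. Hence
\begin{equation}
\label{eq:lhs}
\lim_{r\to\infty}\frac1r\langle g,\Delta\psi_r\rangle\geq2.
\end{equation}

\textbf{The right-hand side:}
Put $H=q^2-\frac13>1$. Let $|\gamma|>2m$. Every vertex within distance $a$ of $\gamma$ has distance greater than $m+1$ from the root. Proposition \ref{prop:harnack} therefore shows that $g\leq H^ag(\gamma)$ on the ball of radius $a$ around $\gamma$. Also $(P_ag)(\gamma)=g(\gamma)$. It follows that
\begin{equation*}
\sigma_a(g)(\gamma)^2\leq P_a(g^2)(\gamma)\leq H^ag(\gamma)^2.
\end{equation*}
The function $\psi_r$ is $1$-Lipschitz. So $\sigma_b(\psi_r)\leq b$, and $\sigma_b(\psi_r)$ vanishes outside the ball $B_{r+b}$ of radius $r+b$ around the root. The finitely many vertices with $|\gamma|\leq2m$ contribute a bounded amount. Thus
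\begin{equation*}
\limsup_{r\to\infty}\frac1r\langle\sigma_a(g),\sigma_b(\psi_r)\rangle
\leq bH^{a/2}\limsup_{r\to\infty}\frac1r\langle g,1_{B_r}\rangle.
\end{equation*}
We have $\pi(B_r)\leq\sum_{k\leq r}d(X^k)^2\leq\delta^{2r+2}$. The number $\langle P^k1_{\{\one\}},1_{B_r}\rangle$ is a probability, so it is at most $1$. It is also at most $x_0^k\delta^{r+1}$, by the Cauchy--Schwarz inequality. Summing over $k$, we obtain
\begin{equation}
\label{eq:rhs}
\limsup_{r\to\infty}\frac1r\langle\sigma_a(g),\sigma_b(\psi_r)\rangle\leq bH^{a/2}\,\frac{\log\delta}{\log(1/x_0)}.
\end{equation}

\textbf{Conclusion:}
By \eqref{eq:lhs}, \eqref{eq:rhs} and Proposition \ref{prop:mixing},
\begin{equation*}
2\leq3q^2b\,\Bigl(1-\frac1{3q^2}\Bigr)^{a/2}\frac{\log\delta}{\log(1/x_0)}.
\end{equation*}
Since $q^2<\lambda$ and $a\geq m/2-1$, this says that $e^{m/(12\lambda)}=O(m\lambda\log\lambda)$. Hence $m/\lambda=O(\log\lambda)$.
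\end{proof}

\section{Supertransitivity in finite depth}

\subsection{Integer index}

At integer index, the spectral measure of $Y=X\bar X$ is invariant under Galois conjugation. This keeps it away from its Temperley--Lieb counterpart.

\begin{theorem}
\label{thm:integer}
A finite depth subfactor planar algebra of integer index $\lambda>4$ is not $8$-supertransitive.
\end{theorem}

\begin{proof}
Let $\nu$ be the spectral measure of $Y$ with respect to the trace $\tau$ on the fusion algebra. It is a probability measure on a finite set of totally non-negative algebraic integers, and its moments are integers. All dimensions in $\cC$ are rational. By Theorem \ref{thm:fusion}(2), the masses of the atoms of $\nu$ are therefore rational.

Consequently, the image of $\nu$ under any automorphism of $\overline\QQ$ has the same moments as $\nu$, and so equals $\nu$. This means that $\nu$ is a convex combination of uniform measures on Galois orbits. Theorem \ref{thm:siegel} gives
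\begin{equation}
\label{eq:siegel}
\int y\,\mathrm d\nu(y)\geq\nu(\{1\})+\tfrac32\bigl(1-\nu(\{0\})-\nu(\{1\})\bigr).
\end{equation}

Suppose that $\cP$ is $8$-supertransitive. Then $f_0,f_2,f_4,f_6,f_8$ are distinct simple objects of $\cC$. So the polynomials $h_j(y)=t_{2j}(\sqrt y)$, $0\leq j\leq4$, are orthonormal in $L^2(\nu)$. Bessel's inequality for the indicator function of a point $y$ gives $\nu(\{y\})\sum_jh_j(y)^2\leq1$.

The values of $h_0,\dots,h_4$ at $0$ are $1,-1,1,-1,1$, and their values at $1$ are $1,0,-1,1,0$. Hence $\nu(\{0\})\leq1/5$ and $\nu(\{1\})\leq1/3$. The right-hand side of \eqref{eq:siegel} is then at least $31/30$. But its left-hand side is $\dim\Hom(\one,X\bar X)=1$.
\end{proof}

\subsection{Arbitrary index}

For general $\lambda$ the spectral measure need not be Galois invariant, and we use the twists of the centre instead. We begin with a standard equidistribution estimate.

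\begin{lemma}
\label{lem:mean}
Let $L$ be a cyclotomic field and $\zeta$ a root of unity. The mean of the conjugates of $\zeta$ over $L$ has modulus at most $[L(\zeta):L]^{-1}$. In particular, for fixed $L$ it tends to $0$ as the order of $\zeta$ tends to infinity.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, both the mean and the degree are products of the corresponding quantities for the primary components of $\zeta$. So let $\zeta\notin L$ have order $p^j$ with $p$ prime. If $j\geq2$, then the set of conjugates is stable under multiplication by the $p$-th roots of unity, and its mean is $0$. If $j=1$, then there are $p-1$ conjugates, with sum $-1$.
\end{proof}

\begin{proposition}
\label{prop:fixed-index}
For each $\lambda>4$, the supertransitivity of finite depth subfactor planar algebras of index $\lambda$ is bounded.
\end{proposition}

\begin{proof}
Suppose that for every $s\geq2$ there is an $s$-supertransitive example. By Theorem \ref{thm:fusion}(1), the index $\lambda$ lies in a cyclotomic field $L$. Let $\cC$ be the fusion category of the $s$-th example.

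For $k\leq s$, the space $\Hom(\one,Y^{\ot k})$ has a basis consisting of the non-crossing pairings of $2k$ points on a circle. The cyclic rotation turns these by two steps. Every such pairing joins some two neighbouring points, so an invariant one joins only neighbouring points. The trace of the rotation is therefore $1$ for $k=1$ and $2$ for $2\leq k\leq s$.

Consider the positive measure on the circle $\TT$ given by
\begin{equation*}
\sum_Z\frac{d(Z)\dim\Hom_\cC(Y,Z)}{\dim\cC}\,\delta_{\theta_Z}.
\end{equation*}
Its coefficients lie in $L$. Let $\mu_s$ be obtained from it by replacing each $\delta_{\theta_Z}$ with the uniform probability measure on the conjugates of $\theta_Z$ over $L$. This does not change those Fourier coefficients that lie in $L$. So Theorem \ref{thm:fusion}(3) gives
\begin{equation*}
\mu_s(\TT)=\lambda,\qquad\int w\,\mathrm d\mu_s(w)=1,\qquad\int w^k\,\mathrm d\mu_s(w)=2\quad(2\leq k\leq s).
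\end{equation*}
As $s\to\infty$, the measures $\mu_s$ thus converge weakly to
\begin{equation*}
\mu=2\delta_1+(\lambda-2-2\cos t)\frac{\mathrm dt}{2\pi},\qquad w=e^{it}.
\end{equation*}

Put $h(w)=w^2-w$, so that $h(1)=0$, $|h|\leq2$ and $\int h\,\mathrm d\mu_s=1$. By Lemma \ref{lem:mean}, there is $N$ such that the mean of $h$ over the $L$-conjugates of any root of unity of order greater than $N$ has modulus at most $1/(2\lambda)$. Let $F$ be the finite set of roots of unity of orders $2,\dots,N$. Then
\begin{equation*}
1=\int h\,\mathrm d\mu_s\leq\tfrac12+2\mu_s(F).
\end{equation*}
But $F$ is closed and $\mu(F)=0$, so $\mu_s(F)\to0$. This is a contradiction.
\end{proof}

The spectral gap and the next lemma will leave only finitely many indices to consider.

\begin{lemma}
\label{lem:finitely-many}
Let $M>1$ and $0<\kappa<1$. Only finitely many cyclotomic integers $\lambda\in[1,M]$ have the property that all their other conjugates have modulus at most $\kappa\lambda$.
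\end{lemma}

\begin{proof}
Otherwise there is a convergent sequence $\lambda_i\to\lambda$ of distinct such numbers. By Theorem \ref{thm:loxton}, after passing to a subsequence we may write $\lambda_i=\Sigma(\zeta_i)$. Here $\zeta_i$ is a torsion point of a fixed torus $\TT^N$, and $\Sigma$ is the sum of the coordinates.

For $k\in\ZZ^N$ write $w\mapsto w^k$ for the corresponding character of $\TT^N$. By a diagonal argument we may assume that, for each $k$, either the sequence $(\zeta_i^k)_i$ is eventually constant or its orders tend to infinity. The characters of the first kind form a subgroup $\Lambda\leq\ZZ^N$, which is finitely generated. Dropping finitely many terms, we may assume that $\zeta_i^k=\zeta_1^k$ for all $k\in\Lambda$ and all $i$. So all $\zeta_i$ lie in the coset
\begin{equation*}
K=\{w\in\TT^N\mid w^k=\zeta_1^k\text{ for all }k\in\Lambda\}
\end{equation*}
of the annihilator of $\Lambda$.

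Let $L$ be the cyclotomic field generated by the coordinates of $\zeta_1$, and let $\Omega_i$ be the set of conjugates of $\zeta_i$ over $L$. Then $\Omega_i\subset K$. By Lemma \ref{lem:mean}, the mean of $w^k$ over $\Omega_i$ tends to $0$ for every $k\notin\Lambda$. Hence the uniform measures on $\Omega_i$ converge to the translated Haar measure on $K$. In particular, each point of $K$ is a limit of points $w_i\in\Omega_i$.

The number $\Sigma(w_i)$ is a conjugate of $\lambda_i$. Passing to the limit, we get
\begin{equation*}
\Sigma(K)\subset\{\lambda\}\cup\{y\in\CC\mid|y|\leq\kappa\lambda\}.
\end{equation*}
Since $\lambda_i\in\Sigma(K)$ and $\lambda_i\to\lambda$, we have $\lambda_i=\lambda$ for all large $i$. This contradicts the choice of the sequence.
\end{proof}

\begin{theorem}
\label{thm:main}
For every $M>4$ there is an integer $s(M)$ such that every $s(M)$-supertransitive subfactor planar algebra with index in $(4,M]$ equals $\TL$.
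\end{theorem}

\begin{proof}
Consider the planar algebras $\cP\neq\TL$ with index $\lambda\in(4,M]$ and $m>\max(5,m_0,CM\log M)$. Here $C$ and $m_0$ are the constants from Theorem \ref{thm:finite-depth} and Proposition \ref{prop:gap}. Each such $\cP$ has finite depth, so $\lambda$ is a cyclotomic integer by Theorem \ref{thm:fusion}(1).

The operator $\lambda P^2$ is similar to the square of the adjacency matrix of the principal graph. This is an integer matrix having $\lambda$ as an eigenvalue, so all conjugates of $\lambda$ are eigenvalues too. By Proposition \ref{prop:gap}, those different from $\lambda$ lie in $[0,x_0^2\lambda]$. Lemma \ref{lem:finitely-many} now shows that only finitely many values of $\lambda$ occur. For each of them, $m$ is bounded by Proposition \ref{prop:fixed-index}.
\end{proof}

\section{Applications}
\label{sec:applications}

\subsection{One moment determines a free quantum group}

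\begin{theorem}
\label{thm:moments}
There is an absolute constant $C$ such that the following statements hold.
\begin{enumerate}
\item Let $n\geq3$ and $k\geq Cn^2\log n$. Then $\int_G\chi^{2k}>\Cat_k$ for every proper quantum subgroup $G\subset O_n^+$.
\item Let $n\geq5$ and $k\geq Cn\log n$. Then $\int_G\chi^{k}>\Cat_k$ for every proper quantum subgroup $G\subset S_n^+$.
\end{enumerate}
If $G$ is finite, the same inequalities hold for all $k\geq8$.
\end{theorem}

\begin{proof}
We have $\dim\TL_k=\Cat_k$, so the weak inequalities always hold. Suppose that equality holds. In case (2), the representation $u$ of $S_n^+$ is contained in $u^{\ot k}$, and so equality implies $\dim\Fix_G(u)=1$. In both cases, Theorem \ref{thm:banica} therefore gives a $k$-supertransitive subfactor planar algebra $\cP$ of integer index greater than $4$.

If $G$ is finite, then $\cP$ has finite depth, and $k\leq7$ by Theorem \ref{thm:integer}. In general, Theorems \ref{thm:finite-depth} and \ref{thm:integer} show that $\cP=\TL$, provided that $C$ is large enough.

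In case (2), it follows that $G$ and $S_n^+$ have the same invariant vectors, so $G=S_n^+$. In case (1), it follows that $G$ and $O_n^+$ have the same invariant vectors in all even tensor powers of $u$. An odd tensor power is a sum of representations $f_j$ with $j$ odd. These are irreducible for $G$ and have dimension greater than $1$, so they contain no non-zero invariant vectors. Hence $G=O_n^+$.
\end{proof}

The easy quantum group $H_n^{[\infty]}$ behaves in the opposite way for $n\geq2$. By \cite{RW15}, it is the semi-direct product of the dual of $\ZZ_2^{*n}$ with $S_n$. The group $\ZZ_2^{*n}$ is finitely generated and residually finite. So for each $k$ it has a characteristic subgroup of finite index containing no non-trivial word of length at most $k$. Dividing by this subgroup gives a finite quantum subgroup of $H_n^{[\infty]}$ whose character has the same moments as that of $H_n^{[\infty]}$ up to order $k$.

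\medskip
In the rest of this section, $\mathbb G$ is either $O_n^+$ with $n\geq3$ or $S_n^+$ with $n\geq5$. We fix $k$ as in Theorem \ref{thm:moments}, and we put $l=2k$ in the first case and $l=k$ in the second.

\subsection{A finite test for inner faithfulness}

A \emph{matrix model} of size $N$ is a unital $*$-homomorphism $C(\mathbb G)\to M_N(\CC)$. It is determined by the image $U\in M_n(M_N(\CC))$ of $u$, so the models of a given size form a real algebraic variety. The smallest quantum subgroup $G_U\subset\mathbb G$ through which a model factors is its \emph{Hopf image}. The model is \emph{inner faithful} if $G_U=\mathbb G$. By Banica and Bichon \cite{BB10}, for every $j$ we have
\begin{equation}
\label{eq:hopf}
\Fix\nolimits_{G_U}(u^{\ot j})=\{\xi\in(\CC^n)^{\ot j}\mid U^{\ot j}(\xi\ot1)=\xi\ot1\}.
\end{equation}
A priori, inner faithfulness involves all values of $j$.

\begin{corollary}
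A matrix model $U$ of $\mathbb G$ is inner faithful if and only if the space \eqref{eq:hopf} has dimension $\Cat_k$ for $j=l$. In particular, the inner faithful models of any given size form a Zariski open subset of the variety of all models of that size.
\end{corollary}

\begin{proof}
The equivalence is Theorem \ref{thm:moments} applied to $G_U$. The dimension is always at least $\Cat_k$. So the condition is a lower bound on the rank of a matrix whose entries are polynomials in the entries of $U$.
\end{proof}

\subsection{Maximal quantum subgroups}

\begin{corollary}
Every proper quantum subgroup of $\mathbb G$ is contained in a maximal proper quantum subgroup.
\end{corollary}

\begin{proof}
Let $(G_i)$ be a chain of proper quantum subgroups, and let $G$ be the quantum subgroup they generate. By Tannaka--Krein duality, $\Fix_G(u^{\ot l})=\bigcap_i\Fix_{G_i}(u^{\ot l})$. The spaces on the right form a chain of finite dimensional spaces, each of dimension greater than $\Cat_k$ by Theorem \ref{thm:moments}. Their intersection is one of them, so $G\neq\mathbb G$. Zorn's lemma now applies.
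\end{proof}

\end{document}
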